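\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ddc}{dd^c}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\HP}{\mathbb H}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\title[Smooth geodesic rays and Donaldson's conjecture]{Smooth Geodesic Rays and the Failure of Donaldson's Stability Conjecture}
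\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In every dimension at least four, we construct a polarized manifold without holomorphic vector fields that has no constant scalar curvature K\"ahler metric, although the K-energy grows linearly along every nontrivial smooth geodesic ray. On a ruled surface, we find a K\"ahler metric from which no smooth destabilizing ray issues, although such rays issue from other metrics in its class. Both existence assertions of Donaldson's geodesic stability conjecture therefore fail in their original smooth form. The proofs rest on two rigidity theorems. Along a smooth ray, either the K-energy falls logarithmically below its asymptotic linear growth, or the volume concentrates at a single valuation. A normal ample test configuration with reduced central fiber is asymptotic to a smooth ray if and only if that fiber is smooth, which is a converse to the theorem of Arezzo and Tian.
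\end{abstract}
\maketitle

\section{Introduction and main results}

A weak geodesic can leave the space of K\"ahler metrics, as the recent examples of Xiao--Yao \cite{xiao-yao} and Guo--Sheng \cite{guo-sheng} show. The main use of geodesics, however, is to detect canonical metrics. For that purpose one may choose both the initial point and the direction, and so one might hope to avoid the bad geodesics. We prove that this is not always possible. We first determine the behavior at infinity of a smooth ray with bounded K-energy, and then exhibit manifolds on which no such ray exists.

Let $(X,L)$ be a polarized manifold of dimension $n$. Fix a Hermitian metric on $L$ with K\"ahler curvature form $\omega$, and put
\[
 \HH_\omega=\{u\in C^\infty(X,\mathbb R):\omega_u:=\omega+\ddc u>0\},
 \qquad \ddc=\ii\partial\bar\partial,\qquad V=\int_X\omega^n.
\]
Write $\tau=t+\ii s$ and $\HP=\{t>0\}$. A \emph{smooth geodesic ray} is a smooth path $u=(u_t)_{t\ge0}$ in $\HH_\omega$ such that $U(x,\tau)=u_t(x)$ satisfies
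\begin{equation}\label{eq:hcma}
 \Omega^{n+1}=0,\qquad \Omega:=\pr_X^*\omega+\ddc U .
\end{equation}
It is \emph{trivial} if $u_t=u_0+ct$. The Mabuchi K-energy $\MM$ is convex along a ray, and we write $\MM^\infty(u)=\lim_{t\to\infty}\MM(u_t)/t$ for its slope.

Donaldson \cite[Conjecture/Question~12]{donaldson} proposed that the following statements are equivalent.
\begin{enumerate}
\item[(D1)] The class $[\omega]$ contains no constant scalar curvature K\"ahler (cscK) metric.
\item[(D2)] There is a smooth geodesic ray with $\frac{d}{dt}\MM(u_t)<0$ for all $t\ge0$.
\item[(D3)] A ray as in (D2) issues from every point of $\HH_\omega$.
\end{enumerate}
Suppose that $X$ has no nonzero holomorphic vector field. Then (D3)$\Rightarrow$(D2)$\Rightarrow$(D1), because a cscK metric makes $\MM$ coercive \cite{bdl}. In the other direction, Chen and Cheng \cite{chen-cheng} proved a geodesic stability criterion with rays of finite energy. Darvas and Lu \cite{darvas-lu} proved a uniform version with rays of bounded complex Hessian, and they expected that this regularity is essentially optimal. Nonsmoothness of particular geodesics does not decide whether (D2) holds. Indeed, every $X$ carries nontrivial smooth rays, for instance rotationally symmetric ones supported in a coordinate ball.

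\begin{theorem}\label{thm:main}
For every $n\ge4$ there is a polarized manifold $(X,L)$ of dimension $n$, without nonzero holomorphic vector fields, such that $[\omega]$ contains no cscK metric and
\[
 \MM^\infty(u)>0
\]
for every nontrivial smooth geodesic ray $u$, whatever its initial point. Thus \textup{(D1)} does not imply \textup{(D2)}.
\end{theorem}

\begin{theorem}\label{thm:surface}
There is a polarized ruled surface, without nonzero holomorphic vector fields, with the following properties. Statement \textup{(D2)} holds, but there is $u_0\in\HH_\omega$ such that $\MM^\infty(u)>0$ for every nontrivial smooth geodesic ray $u$ issuing from $u_0$. Thus \textup{(D2)} does not imply \textup{(D3)}.
\end{theorem}

Both examples depend on a restriction that applies to all smooth rays. A ray of finite slope has a non-Archimedean Monge--Amp\`ere measure $\mu_u$, which records the valuations at which $\omega_{u_t}^n$ concentrates. We recall it in Section~\ref{sec:na}.

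\begin{theorem}\label{thm:dichotomy}
Every smooth geodesic ray $u$ has finite slope, and at least one of the following holds.
\begin{enumerate}
\item[(a)] There is $c>0$ such that $\MM(u_t)\le\MM^\infty(u)\,t-c\log t$ for all large $t$.
\item[(b)] The measure $\mu_u$ is the Dirac mass at a real valuation $v$ of $\CC(X)$. If $\pi:X\to B$ is a surjective morphism to a Kobayashi hyperbolic projective manifold, then $v$ is trivial on $\pi^*\CC(B)$.
\end{enumerate}
\end{theorem}

A ray is \emph{asymptotic} to a test configuration if it stays at bounded uniform distance from the path of Fubini--Study potentials \eqref{eq:fs} defined by that test configuration. Arezzo and Tian \cite{arezzo-tian} constructed a smooth ray of this kind when the central fiber is smooth. Chen and Tang \cite{chen-tang} gave a toric example with singular central fiber whose ray is not smooth. The next theorem settles the general case.

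\begin{theorem}\label{thm:tc}
Let $(\XX,\mathcal L)$ be a normal ample test configuration with reduced central fiber $\XX_0$. Some smooth geodesic ray is asymptotic to $(\XX,\mathcal L)$ if and only if $\XX_0$ is smooth.
\end{theorem}

\subsection*{Construction and relation to earlier work}
The null curves of $\Omega$ are graphs over a half-plane \cite{semmes,donaldson}. Along each of them the transverse complex structure is a holomorphic map to the Siegel upper half-space. This observation and the resulting Schwarz lemma go back to Burns \cite{burns} and Lempert--Sz\H{o}ke \cite{lempert-szoke}. It shows that the metrics along the ray stretch at most linearly in $t$. The main new step is a consequence of sublinear stretching: a Poincar\'e inequality then forces almost all null curves to define the same valuation. A maximum principle on the null curves, in the spirit of \cite[Section~4]{guo-sheng}, shows that this valuation is trivial on a hyperbolic base.

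The manifold of Theorem~\ref{thm:main} is a free quotient of one of the projective bundles studied by Apostolov, Calderbank, Gauduchon and T\o nnesen-Friedman \cite{acgt}. We choose its class so that the extremal polynomial has a double zero. The K-energy is then bounded below but not coercive. The divisorial stability theory of Boucksom and Jonsson \cite{bj-divisorial} shows that the valuation of a smooth destabilizing ray must come from a rational section of the bundle. We choose the quotient so that there is no rational section. Liu's counterexample to the Yau--Tian--Donaldson conjecture \cite{liu} concerns a different statement, since a smooth ray need not come from a test configuration.

Sections~\ref{sec:null} and~\ref{sec:valuation} prove Theorem~\ref{thm:dichotomy}. Section~\ref{sec:numerical} gives the numerical obstruction, and Section~\ref{sec:model} proves Theorem~\ref{thm:main}. Theorems~\ref{thm:tc} and~\ref{thm:surface} are proved in Sections~\ref{sec:tc} and~\ref{sec:surface}.

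\section{The null curves of a smooth ray}\label{sec:null}

Let $u$ be a smooth geodesic ray. After changing the background metric, we may assume $u_0=0$. The kernel of $\Omega$ defines a foliation of $X\times\overline\HP$ by holomorphic graphs over $\overline\HP$. Let $\tau\mapsto F_\tau(x)$ be the leaf through $(x,0)$. Its velocity is $-\frac12\nabla^{1,0}\dot u_t$, where the gradient is taken with respect to $\omega_{u_t}$. The maps $F_\tau$ are diffeomorphisms of $X$, and
\begin{equation}\label{eq:flow}
 F_\tau^*\omega_{u_t}=\omega,\qquad
 F_{\tau+\ii s}=F_\tau\circ F_{\ii s},\qquad
 \dot u_t\circ F_\tau=\dot u_0 ;
\end{equation}
see \cite{semmes,donaldson}. In particular $F_{\ii s}$ preserves $\omega^n$, and $|u_t|\le Ct$.

Let $J$ be the complex structure of $X$. Put $J_\tau=F_\tau^*J$ and $g_\tau=\omega(\cdot,J_\tau\cdot)$. Thus $g_\tau$ is the pullback of the Riemannian metric of $\omega_{u_t}$, and all the $g_\tau$ have the same volume form. The norm of $\partial_tg_t$ is a fixed multiple of the norm of $\bar\partial\nabla^{1,0}\dot u_t$ at the corresponding point. Mabuchi's second variation formula \cite{mabuchi} therefore reads
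\begin{equation}\label{eq:second}
 \frac{d^2}{dt^2}\MM(u_t)=c_0\int_X|\partial_tg_t|_{g_t}^2\,\omega^n,
 \qquad c_0>0 .
\end{equation}

\begin{lemma}\label{lem:schwarz}
For $t>0$, the quadratic forms $g_t/t$ are nonincreasing and the forms $tg_t$ are nondecreasing. Consequently $\MM^\infty(u)$ is finite, and
\begin{equation}\label{eq:distortion}
 C^{-1}t^{-1}g_0\le g_t\le Ct\,g_0\qquad(t\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Fix $x\in X$ and a nonzero vector $e\in T_xX$. Choose linear coordinates $(q,p)$ on $T_xX$ with $\omega=\sum dq_j\wedge dp_j$ and $e=\partial/\partial q_1$. Since $J_\tau$ is compatible with $\omega$, its $(1,0)$-forms at $x$ have a unique basis
\[
 dq_j+\sum_kZ_{jk}(\tau)\,dp_k,
\]
with $Z$ symmetric and $Y=\operatorname{Im}Z$ positive definite. These forms are also spanned by the differentials of the components of $F_\tau$, which are holomorphic in $\tau$. Hence $Z$ is holomorphic. We have $g_\tau(e,e)=(Y^{-1})_{11}$, so
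\[
 \frac1{g_\tau(e,e)}=\min\{a^{\mathsf T}Y(\tau)a:\ a\in\mathbb R^n,\ a_1=1\}.
\]
Each function in the minimum is positive and harmonic on $\HP$. For such a function $y$, Harnack's inequality says that $ty(t)$ is nondecreasing and $y(t)/t$ is nonincreasing. Both properties pass to the minimum, which proves the first assertion. Comparison with $g_1$ gives \eqref{eq:distortion}. We also obtain $|\partial_tg_t|_{g_t}^2\le2n/t^2$, so the slope is finite by \eqref{eq:second}.
\end{proof}

The lemma defines a measurable semipositive form $g_\infty=\lim_{t\to\infty}g_t/t$.

\begin{lemma}\label{lem:log}
If $g_\infty\ne0$ on a set of positive measure, then alternative \textup{(a)} of Theorem~\ref{thm:dichotomy} holds.
\end{lemma}

\begin{proof}
If $g_\infty(e,e)>0$, then $g_{2T}(e,e)/g_T(e,e)\to2$. At the base point of $e$, therefore,
\[
 \log2-o(1)\le\int_T^{2T}|\partial_tg_t|_{g_t}\,dt
 \le\Bigl(T\int_T^{2T}|\partial_tg_t|_{g_t}^2\,dt\Bigr)^{1/2}.
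\]
Write $m(t)=\MM(u_t)$. Fatou's lemma and \eqref{eq:second} give $m'(2T)-m'(T)\ge c/T$ for large $T$, with $c>0$. By convexity, $m'(T)\le\MM^\infty(u)-c/T$. Integrating, and decreasing $c$ slightly, gives (a).
\end{proof}

We shall use the following classical consequence of the Riesz representation on a half-plane \cite[Section~16.1]{hormander}.

\begin{lemma}\label{lem:halfplane}
Let $\phi\not\equiv-\infty$ be subharmonic on $\HP$, with $\phi\le C_0+C_1t$. There is a real number $a(\phi)$ such that
\[
 r^{-1}\phi(r\tau)\longrightarrow a(\phi)\,t\quad\text{in }L^1_{\mathrm{loc}}(\HP)\text{ as }r\to\infty,
 \qquad\text{and}\qquad \phi\le C_0+a(\phi)\,t .
\]
\end{lemma}

\section{Concentration at one valuation}\label{sec:valuation}

\subsection{The valuation of a generic leaf}

\begin{proposition}\label{prop:valuation}
Suppose $g_\infty=0$ almost everywhere. There is a real valuation $v$ of $\CC(X)$, trivial on $\CC$, such that for each $f\in\CC(X)^*$ and almost every $x\in X$,
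\begin{equation}\label{eq:valuation}
 r^{-1}\log|f(F_{r\tau}x)|^2\longrightarrow-v(f)\,t
 \quad\text{in }L^1_{\mathrm{loc}}(\HP).
\end{equation}
\end{proposition}

\begin{proof}
For a nonzero section $\sigma\in H^0(X,kL)$, set
\[
 \phi_\sigma(\tau,x)=\bigl(\log|\sigma|^2-ku_t\bigr)(F_\tau x).
\]
Since $\Omega$ vanishes on the leaves, $\phi_\sigma(\cdot,x)$ is subharmonic. It is bounded above by $C_0+C_1t$, and it is not identically $-\infty$ if $\sigma(x)\ne0$. Let $a_\sigma(x)$ be its slope from Lemma~\ref{lem:halfplane}. We claim that $a_\sigma$ is constant almost everywhere.

Fix $A>0$ and put $w_t=\max(\log|\sigma|^2-ku_t,-At)$. This Lipschitz function is $k\omega_{u_t}$-plurisubharmonic, and $0\le w_t+At\le Ct$ for $t\ge1$. Multiply the lower bound for its Laplacian by $w_t+At$ and integrate by parts. After pulling back by $F_t$, we obtain
\[
 \int_X|d(w_t\circ F_t)|_{g_t}^2\,\omega^n\le Ct .
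\]
Let $\kappa_t(x)$ be the largest eigenvalue of $g_t$ relative to $g_0$. By hypothesis $\kappa_t/t\to0$ almost everywhere, and $\kappa_t/t$ is bounded by \eqref{eq:distortion}. Hence
\[
 \int_X|d(w_t\circ F_t)|_{g_0}\,\omega^n
 \le\Bigl(\int_X\kappa_t\,\omega^n\Bigr)^{1/2}(Ct)^{1/2}=o(t).
\]
Let $\overline w(t)$ be the mean of $w_t\circ F_t$. The $L^1$ Poincar\'e inequality of the fixed metric $g_0$, together with \eqref{eq:flow}, gives
\begin{equation}\label{eq:concentration}
 \int_X|w_t\circ F_{t+\ii s}-\overline w(t)|\,\omega^n=o(t),
\end{equation}
and the left side does not depend on $s$.

Let $K\subset\HP$ be a closed square. For almost every $x$, the functions $r^{-1}w_{rt}(F_{r\tau}x)$ converge in $L^1(K)$ to $\max(a_\sigma(x),-A)\,t$. They are uniformly bounded, so the convergence holds in $L^1(K\times X)$. By \eqref{eq:concentration}, the limit is also the limit of the functions $r^{-1}\overline w(rt)$, which do not depend on $x$. Thus $\max(a_\sigma,-A)$ is constant almost everywhere. Letting $A\to\infty$ proves the claim.

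Denote the constant by $-\chi(\sigma)$. The convergence in Lemma~\ref{lem:halfplane} gives
\[
 \chi(\sigma\sigma')=\chi(\sigma)+\chi(\sigma'),\qquad
 \chi(\sigma+\sigma')\ge\min\{\chi(\sigma),\chi(\sigma')\},
\]
where the sections have the same degree in the second relation. Every rational function is a quotient of two sections of the same degree. The formula $v(\sigma/\sigma')=\chi(\sigma)-\chi(\sigma')$ therefore defines a valuation satisfying \eqref{eq:valuation}.
\end{proof}

\begin{proposition}\label{prop:base}
In Proposition~\ref{prop:valuation}, let $\pi:X\to B$ be a surjective morphism to a Kobayashi hyperbolic projective manifold. Then $v$ is trivial on $\pi^*\CC(B)$.
\end{proposition}

\begin{proof}
Otherwise the restriction of $v$ is centered on a proper subvariety of $B$. Choose a basis $e_0,\dots,e_N$ of sections of a sufficiently ample line bundle on $B$, with $e_0$ vanishing on that subvariety. Then $c:=\max_jv(e_0/e_j)>0$. Put
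\[
 \phi(\tau,x)=\log\frac{|e_0|^2}{\sum_j|e_j|^2}(\pi F_\tau x)\le0 .
\]
The curve $\tau\mapsto\pi F_\tau(x)$ has speed at most $C/(1+t)$, uniformly in $x$. For $t\ge1$ this follows from the hyperbolicity and compactness of $B$. For $t\le1$ it follows from the formula for the velocity of the leaves. Hence $\phi-C'\log(1+t)$ is subharmonic in $\tau$, for a constant $C'$ independent of $x$.

By \eqref{eq:valuation}, this nonpositive function has slope $-c$ for almost every $x$. Lemma~\ref{lem:halfplane} gives
\[
 \phi(t,x)\le C'\log(1+t)-ct
\]
for almost every $x$, and then for every $x$ by continuity. But $\pi\circ F_t$ is surjective, so $\sup_x\phi(t,x)$ is a finite number independent of $t$. This is a contradiction.
\end{proof}

\subsection{The Monge--Amp\`ere measure at infinity}\label{sec:na}

Let $X^{\mathrm{an}}$ be the Berkovich space of $X$ for the trivial absolute value on $\CC$. Given sections $\sigma_0,\dots,\sigma_N$ of $kL$ without common zero and integers $\lambda_j$, put
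\begin{equation}\label{eq:fs}
 \psi_t=\frac1k\log\sum_je^{\lambda_jt}|\sigma_j|^2,\qquad
 \psi(v)=\frac1k\max_j\bigl(\lambda_j-v(\sigma_j)\bigr).
\end{equation}
The functions $\psi$ span a dense subspace of $C^0(X^{\mathrm{an}})$. We use three known results. Here $\norm\mu_L$ is the energy of a probability measure $\mu$ on $X^{\mathrm{an}}$, and $A_X$ is the log discrepancy.

\begin{enumerate}
\item[(N1)] A finite-energy geodesic ray of finite slope is maximal \cite[Theorem~1.1]{li}. Maximal rays from a fixed point, modulo linear functions of $t$, correspond bijectively to probability measures of finite energy \cite{bbj,bj-global}. The measure $\mu_u$ of a maximal ray $u$ satisfies
\[
 \lim_{t\to\infty}\frac1{tV}\int_X\psi_t\,\omega_{u_t}^n=\int\psi\,d\mu_u
\]
for all data \eqref{eq:fs}; see \cite{bhj} and \cite[Section~4]{li}. Trivial rays correspond to the Dirac mass at the trivial valuation.

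\item[(N2)] The function $\varepsilon\mapsto\norm\mu_{L+\varepsilon K_X}$ is differentiable at $0$ \cite{bj-divisorial}. With the usual normalization of $\MM$, every maximal ray satisfies $\MM^\infty(u)=\beta(\mu_u)$, where
\[
 \beta(\mu)=\int A_X\,d\mu+\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\norm\mu_{L+\varepsilon K_X}.
\]
The inequality $\ge$ is in \cite{li}. Equality is \cite[Theorem~C]{bj-ytd}; see also \cite{darvas-zhang,trusiani}.

\item[(N3)] Let $E_1,\dots,E_r\subset X$ be distinct prime divisors and $v_i=a_i^{-1}\ord_{E_i}$, with $a_i$ positive integers. For $c\in\mathbb R^r$ with smallest entry $c_*$, put
\[
 f_L(c)=c_*+\frac1{\vol L}\int_{c_*}^\infty
 \vol\Bigl(L-\sum_ia_i(\lambda-c_i)_+E_i\Bigr)\,d\lambda .
\]
Then $f_L$ is concave, and $\norm{\sum m_i\delta_{v_i}}_L=\sup_c\,(f_L(c)-m\cdot c)$ for every probability vector $m$ \cite[Section~2]{bj-divisorial}.
\end{enumerate}

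\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
The slope is finite by Lemma~\ref{lem:schwarz}. By Lemma~\ref{lem:log}, we may assume that $g_\infty=0$ almost everywhere. Let $v$ be given by Proposition~\ref{prop:valuation}. For data \eqref{eq:fs}, the difference $\psi_t-\psi_0$ is bounded by $Ct$ and is a function of $t$ and the ratios $|\sigma_j/\sigma_0|$. Since $\min_jv(\sigma_j)=0$, formula \eqref{eq:valuation} gives
\[
 r^{-1}\psi_{rt}(F_{r\tau}x)\longrightarrow\psi(v)\,t\quad\text{in }L^1(K\times X)
\]
for every closed square $K\subset\HP$. Integrating and using \eqref{eq:flow} and (N1), we obtain $\int\psi\,d\mu_u=\psi(v)$. Hence $\mu_u=\delta_v$. Proposition~\ref{prop:base} gives the remaining assertion.
\end{proof}

\section{A numerical obstruction}\label{sec:numerical}

For a prime divisor $Z\subset X$, write $\beta(Z)=\beta(\delta_{\ord_Z})$. This is the invariant of Dervan and Legendre \cite{dervan-legendre}, up to normalization. By (N3),
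\begin{equation}\label{eq:beta}
 \beta(Z)=1+\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}S_{L+\varepsilon K_X}(Z),
 \qquad S_L(Z)=\frac1{\vol L}\int_0^\infty\vol(L-\lambda Z)\,d\lambda .
\end{equation}
Thus $\beta(Z)$ depends only on the numerical class of $Z$. A nonreduced representative of that class gives a measure with the same energy term and smaller entropy.

\begin{lemma}\label{lem:numerical}
Suppose that $\MM$ is bounded below. If a prime divisor $Z$ is numerically equivalent to a nonreduced effective integral divisor, then $\beta(Z)>0$.
\end{lemma}

\begin{proof}
Write the nonreduced divisor as $E=\sum a_iE_i$, with $a_1\ge2$, and use the notation of (N3). The function $f_L$ is nondecreasing in each variable and commutes with adding a constant to all variables. A supergradient $m$ of $f_L$ at $0$ is therefore a probability vector. Put $\mu=\sum m_i\delta_{v_i}$. For every ample class $L'$,
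\[
 \norm\mu_{L'}\ge f_{L'}(0)=S_{L'}(Z)=\norm{\delta_{\ord_Z}}_{L'},
\]
with equality at $L'=L$. The two energies are differentiable along $L+\varepsilon K_X$, so their derivatives at $\varepsilon=0$ agree. Since $A_X(v_i)=1/a_i$,
\begin{equation}\label{eq:drop}
 \beta(Z)-\beta(\mu)=1-\sum_i\frac{m_i}{a_i}\ge\frac{m_1}2 .
\end{equation}

We check that $m_1>0$. This is clear if $r=1$. If $r\ge2$, then for $\varepsilon>0$,
\[
 m_1\varepsilon\ge f_L(\varepsilon,0,\dots,0)-f_L(0)
 =\frac1{\vol L}\int_0^\infty\Bigl[\vol\bigl(L-\lambda E+a_1\min(\lambda,\varepsilon)E_1\bigr)-\vol(L-\lambda E)\Bigr]d\lambda .
\]
The integrand is nonnegative. On a fixed interval of small positive $\lambda$, the classes involved are ample, and the integrand is at least $c\varepsilon$ for small $\varepsilon$ because $L^{n-1}\cdot E_1>0$. Hence $m_1>0$.

The lower bound for $\MM$ extends to finite-energy potentials. Applying (N2) to the maximal ray of $\mu$ gives $\beta(\mu)\ge0$, and \eqref{eq:drop} finishes the proof.
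\end{proof}

\begin{corollary}\label{cor:bundle}
Let $X=\PP(W)\to B$, where $W$ has rank two and $B$ is a product of curves of genus at least two. Suppose that $\MM$ is bounded below, and let $u$ be a nontrivial smooth geodesic ray with $\MM^\infty(u)\le0$. Then $\mu_u=\delta_{c\ord_Z}$ for some $c>0$ and some prime divisor $Z$ dominating $B$. Moreover:
\begin{enumerate}
\item $\beta(Z)=0$, and every effective integral divisor numerically equivalent to $Z$ is reduced;
\item $Z$ is preserved by every automorphism of $X$ that preserves $\omega$ and all the $u_t$.
\end{enumerate}
\end{corollary}

\begin{proof}
The lower bound forces $\MM^\infty(u)=0$ and excludes alternative (a) of Theorem~\ref{thm:dichotomy}. Thus $\mu_u=\delta_v$ with $v$ trivial on $\CC(B)$. By (N1), $v$ is nontrivial. A nontrivial valuation of $\CC(B)(z)$ that is trivial on $\CC(B)$ is a multiple of the order at a closed point of the generic fiber. This gives $c$ and $Z$. By (N2) and homogeneity, $c\beta(Z)=0$, so Lemma~\ref{lem:numerical} gives (1). An automorphism as in (2) commutes with the maps $F_\tau$, and so preserves $v$ by \eqref{eq:valuation}.
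\end{proof}

\section{The semistable model}\label{sec:model}

\subsection{The bundle and its quotient}

Let $C$ be an \'etale double cover of a curve of genus $70$, with covering involution $\iota$. Thus $C$ has genus $139$. Let $A$ be the pullback to $C$ of a line bundle of degree $8$. It has degree $16$, and $\iota$ acts on it. Let $\Gamma$ be a curve of genus $3$ with a free involution $\jmath$, such that
\begin{equation}\label{eq:hom}
 \operatorname{Hom}(\operatorname{Jac}C,\operatorname{Jac}\Gamma)=0 .
\end{equation}
A very general \'etale double cover of a genus two curve has this property. Indeed, its Jacobian is isogenous to the product of a simple abelian surface and an elliptic curve, both of which vary in moduli. Set
\[
 B=C\times C\times\Gamma,\qquad W=A_1\oplus A_2,\qquad \pi:Y=\PP(W)\to B,
\]
where $A_i$ is the pullback of $A$ from the $i$th factor. In fiber coordinates $(y_1,y_2)$ on $W$, let $D_i=\{y_i=0\}\subset Y$.

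Define two automorphisms of the total space of $W$ by
\[
 \gamma_1(a,b,c;y_1,y_2)=(\iota b,a,c;\iota y_2,y_1),\qquad
 \gamma_2(a,b,c;y_1,y_2)=(a,b,\jmath c;y_1,-y_2).
\]
They anticommute: $\gamma_1\gamma_2$ and $\gamma_2\gamma_1$ differ by multiplication by $-1$ on the fibers. On $Y$ they generate a group $G\cong\mathbb Z/4\times\mathbb Z/2$. This group acts freely on $B$, because $\jmath$ is free and $\gamma_1^2$ acts on $C\times C$ as $(\iota,\iota)$. Put $X=Y/G$. The line bundle
\[
 L_Y=\OO(D_1+D_2)\otimes\pi^*(A_1^2\otimes A_2^2\otimes K_\Gamma)
\]
is $G$-linearized and descends to a line bundle $L$ on $X$. It is ample, since the metrics \eqref{eq:ansatz} below represent its class.

\begin{lemma}\label{lem:quotient}
The manifold $X$ has no nonzero holomorphic vector field. No $G$-invariant effective divisor on $Y$ has degree one on the fibers of $\pi$.
\end{lemma}

\begin{proof}
Since $B$ has no vector fields, a vector field on $Y$ is a trace-free endomorphism of $W$. The bundles $(A_1\otimes A_2^{-1})^{\pm1}$ have no nonzero sections, so this endomorphism is a multiple of $\operatorname{diag}(1,-1)$. The automorphism $\gamma_1$ changes its sign. This proves the first assertion.

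A divisor of degree one is defined by a nonzero section $e\in H^0(B,W^*\otimes Q)$, for a line bundle $Q$ on $B$. If the divisor is invariant, so is the isomorphism class of $Q$. By \eqref{eq:hom}, $Q=Q'\boxtimes Q''$, with $Q'$ on $C\times C$ and $Q''$ on $\Gamma$. Lift the action of $\gamma_1$ to $Q'$ and that of $\gamma_2$ to $Q''$. These lifts act on different factors and so commute on $Q$. The resulting operators on $H^0(B,W^*\otimes Q)$ are invertible and anticommute. They have no common eigenvector, whereas invariance of the divisor would make $e$ one.
\end{proof}

The second assertion is the usual Brauer obstruction, and it is the only reason for the factor $\Gamma$.

\subsection{The lower bound for the K-energy}

Let $\theta$ be the constant curvature K\"ahler form in $2\pi c_1(A)$. Its Gauss curvature is $(2-2\cdot139)/16=-69/4$. Let $\theta_1,\theta_2$ be its pullbacks, and let $\theta_\Gamma$ be the constant curvature form in $2\pi c_1(K_\Gamma)$. We use the Calabi ansatz as presented in \cite{acgt}. Let $\xi\in[-1,1]$ be the moment coordinate for rotation of the fibers, and let $\vartheta$ be the connection form with $d\vartheta=\theta_1-\theta_2$. The form
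\begin{equation}\label{eq:ansatz}
 (2+\xi)\theta_1+(2-\xi)\theta_2+\theta_\Gamma+d\xi\wedge\vartheta,
\end{equation}
with fiber metric $\Theta^{-1}d\xi^2+\Theta\vartheta^2$, defines a K\"ahler metric in $2\pi c_1(L_Y)$. Here $\Theta$ is any smooth function that is positive on $(-1,1)$ and satisfies $\Theta(\pm1)=0$ and $\Theta'(\pm1)=\mp2$. If $P=(4-\xi^2)\Theta$, the scalar curvature is
\begin{equation}\label{eq:scal}
 \Scal=\frac{-138-P''(\xi)}{4-\xi^2}+\Scal(\theta_\Gamma).
\end{equation}

These metrics are placed on the fixed complex manifold $Y$ by Legendre transform in the fibers. The symplectic potential $w$ satisfies $w''=1/\Theta$, and we normalize it by $w(0)=w'(0)=0$. Along a family of such metrics, the derivative of the K\"ahler potential at fixed points of $Y$ is $-2$ times the derivative of $w$ at fixed $\xi$. If $\Theta$ is even, the metric and its potential are $G$-invariant.

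\begin{proposition}\label{prop:model}
The K-energy of $(X,L)$ is bounded below, and there is no cscK metric in $2\pi c_1(L)$.
\end{proposition}

\begin{proof}
For $0<\varepsilon\le1$, take
\[
 P_\varepsilon=3\xi^2(1-\xi^2)+\varepsilon^2(1-\xi^2)^2 .
\]
The positivity and boundary conditions hold. Let $w_\varepsilon$ be the symplectic potential, and let $\varphi_\varepsilon$ be the K\"ahler potential on $X$, normalized by $\varphi_1=0$. Since $P_0''=6-36\xi^2$, the first term of \eqref{eq:scal} is identically $-36$ when $\varepsilon=0$. Hence
\begin{equation}\label{eq:small}
 |\Scal(\omega_{\varphi_\varepsilon})-\overline{\Scal}|\le C\varepsilon^2,
\end{equation}
where the bar denotes the average. Also
\[
 \partial_\varepsilon w_\varepsilon''
 =-\frac{2\varepsilon(4-\xi^2)}{\bigl(3\xi^2+\varepsilon^2(1-\xi^2)\bigr)^2}.
\]
Integrating twice gives $|\partial_\varepsilon\varphi_\varepsilon|\le C\varepsilon^{-2}$. The Mabuchi distance therefore satisfies $d(0,\varphi_\varepsilon)\le C/\varepsilon$. By \eqref{eq:small}, $\partial_\varepsilon\MM(\varphi_\varepsilon)$ is bounded, so $\MM(\varphi_\varepsilon)$ is bounded.

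Chen's inequality \cite{chen-iii,bb} states that, for $\varphi,\varphi'\in\HH_\omega$,
\[
 \MM(\varphi)\ge\MM(\varphi')-c\,d(\varphi,\varphi')\,
 \norm{\Scal(\omega_{\varphi'})-\overline{\Scal}}_{L^2(\omega_{\varphi'}^n)},
\]
where $c$ depends only on the normalizations. Take $\varphi'=\varphi_\varepsilon$. The last term is $O(\varepsilon)$, so $\MM(\varphi)\ge\liminf_{\varepsilon\to0}\MM(\varphi_\varepsilon)>-\infty$.

Finally, $w_\varepsilon\ge w_1$, with equality at $\xi=0$, so $\sup\varphi_\varepsilon=0$. The Monge--Amp\`ere energy of $\varphi_\varepsilon$ is a negative multiple of
\[
 \int_{-1}^1(w_\varepsilon-w_1)(4-\xi^2)\,d\xi .
\]
This integral tends to $+\infty$, because $1/P_0$ is not integrable at $0$. Thus Aubin's $J$-functional tends to infinity along $\varphi_\varepsilon$, while $\MM$ stays bounded. On a manifold without vector fields, a cscK metric would give $\MM\ge\delta J-C$ for some $\delta>0$ \cite{bdl}. Hence there is none.
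\end{proof}

The same proof shows that the K-energy of $(Y,L_Y)$ is bounded below on all K\"ahler potentials, invariant or not.

\subsection{Exclusion of smooth destabilizing rays}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First take $n=4$. By Lemma~\ref{lem:quotient} and Proposition~\ref{prop:model}, it remains to exclude a nontrivial smooth ray with $\MM^\infty(u)\le0$. Such a ray lifts to a $G$-invariant ray on $Y$ with nonpositive slope. Corollary~\ref{cor:bundle} gives a $G$-invariant prime divisor $Z\subset Y$, of fiber degree $d\ge1$, whose numerical class contains only reduced effective divisors. By Lemma~\ref{lem:quotient}, $d\ge2$.

Write the equation of $Z$ as $\sum_{j=0}^de_jy_1^jy_2^{d-j}=0$, where the $e_j$ are sections of line bundles on $B$. We have $e_d\ne0$, since otherwise $Z$ would contain $D_2$. The term $e_dy_1^d$ is a section of the same line bundle as the whole equation. Hence
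\[
 Z\sim d\,D_1+\pi^*\operatorname{div}(e_d).
\]
The right side is nonreduced, a contradiction.

For $n>4$, multiply $B$, $Y$ and $X$ by $n-4$ canonically polarized curves of genus two, on which $G$ acts trivially. The proof of Proposition~\ref{prop:model} applies to the product metrics. An invariant divisor of degree one would restrict to such a divisor over a general point of the new factors. The rest of the argument is unchanged.
\end{proof}

\section{Smooth rays of test configurations}\label{sec:tc}

Let $(\XX,\mathcal L)$ be as in Theorem~\ref{thm:tc}. Choose an equivariant embedding in $\PP^N\times\CC$ by a multiple $k\mathcal L$. Then $\XX$ is the closure of the image of
\[
 (x,w)\longmapsto\bigl([w^{-\lambda_j}\sigma_j(x)]_j,\,w\bigr),\qquad w\in\CC^*,
\]
for sections $\sigma_j$ and integers $\lambda_j$ as in \eqref{eq:fs}. We put $w=e^{-\tau/2}$, and identify $X$ with the fiber $\XX_w$ by this map. Then $k\omega_{\psi_t}$ is the restriction of the Fubini--Study form $\omega_{\FS}$. Let $\Delta$ be the unit disc.

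\begin{proposition}\label{prop:discs}
Suppose that $u$ is a smooth geodesic ray with $|u_t-\psi_t|\le C$. Then $F_{4\pi\ii}$ is the identity, and $(x,w)\mapsto(F_\tau x,w)$ extends to a diffeomorphism from $X\times\Delta$ onto $\XX|_\Delta$. In particular $\XX_0$ is smooth, and the leaves close up to pairwise disjoint discs.
\end{proposition}

\begin{proof}
We may again assume $u_0=0$. Put $R=F_{4\pi\ii}$. Along each leaf the metric on $L$ with weight $U$ is flat. It therefore has a holomorphic frame of unit length, determined by a unit vector at $\tau=0$. In this frame, define
\[
 \Sigma(\tau,x)=\bigl(e^{\lambda_j\tau/2}\sigma_j(F_\tau x)\bigr)_j\in\CC^{N+1}.
\]
This vector is holomorphic in $\tau$, and $|\Sigma|^2=e^{k(\psi_t-u_t)}(F_\tau x)$ lies between two positive constants. Cauchy's estimate gives
\begin{equation}\label{eq:cauchy}
 |\Sigma(t+4\pi\ii,x)-\Sigma(t,x)|\le C/t .
\end{equation}
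By \eqref{eq:flow}, the two vectors represent the points $F_t(Rx)$ and $F_t(x)$ of $\XX_w$. These points are thus within Fubini--Study distance $C/t$ of each other.

Next we compare $\omega_{u_t}$ with $\omega_{\FS}$. Take an equivariant resolution of $\XX$ that is an isomorphism over the smooth locus and carries a relatively antiample exceptional divisor. On this resolution, $u_t-\psi_t$ extends to the bounded solution of the homogeneous Monge--Amp\`ere equation over $\Delta$, with smooth K\"ahler boundary data. By Phong--Sturm \cite{phong-sturm} (see also \cite{ctw}), such a solution has locally bounded complex Hessian away from the exceptional divisor. Since $\XX_0$ is reduced, $\XX\to\CC$ is smooth along its regular locus. Near any compact subset $K$ of that locus, we therefore have $\omega_{u_t}\le C_K\omega_{\FS}$.

Suppose that $F_t(x)$ approaches such a set $K$ along a sequence $t\to\infty$. Along this sequence, \eqref{eq:cauchy} gives $d_{g_t}(x,Rx)\le C/t$. By \eqref{eq:distortion},
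\[
 d_{g_0}(x,Rx)\le Ct^{1/2}\cdot t^{-1}\longrightarrow0,
\]
so $Rx=x$.

We show that almost every $x$ has this property. Choose a homogeneous polynomial $Q$ that vanishes on the singular locus of $\XX_0$ but on no component of $\XX_0$. Normalize it so that its Fubini--Study norm satisfies $|Q|\le1$. Integration by parts and the bound for $u_t-\psi_t$ give
\[
 \int_{\XX_w}\log|Q|\,\omega_{u_t}^n\ge\int_{\XX_w}\log|Q|\,\omega_{\psi_t}^n-C\ge-C',
\]
where the last step uses the continuity of fiber integrals at $w=0$ \cite{stoll,moriwaki}. For each $t$ and $\delta\in(0,1)$, the set where $|Q|(F_tx)<\delta$ therefore has measure at most $C'/|\log\delta|$. Outside a set of at most this measure, we have $|Q|(F_tx)\ge\delta$ for infinitely many integers $t$. The previous paragraph applies to these points, with $K=\XX_0\cap\{|Q|\ge\delta\}$. Letting $\delta\to0$ gives $R=\mathrm{id}$ almost everywhere, and hence everywhere.

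It follows that $J_\tau$ depends only on $w$. Its Beltrami tensor relative to $J$ is holomorphic in $w$ on the punctured disc and has norm less than one. On $|w|=1$ the norm is at most some $c<1$. The Cauchy integral extends the tensor smoothly to $X\times\Delta$, with norm at most $c$. We obtain a smooth almost complex structure on $X\times\Delta$. Off the central fiber it is the pullback of the complex structure of $\XX$, so it is integrable by continuity. Call the resulting complex manifold $\mathcal Y$. The form $\omega$ is K\"ahler on its central fiber $\mathcal Y_0$.

Since $R=\mathrm{id}$, the shift $\tau\mapsto\tau+4\pi\ii$ multiplies $\Sigma(\cdot,x)$ by a constant. By \eqref{eq:cauchy} this constant is one. The Cauchy integral now extends $\Sigma$ smoothly across $w=0$, without zeros. Thus our map extends to a proper bimeromorphic morphism $\mathcal Y\to\XX|_\Delta$. On $\mathcal Y_0$ it pulls the Fubini--Study class back to the K\"ahler class $k[\omega]$, so it contracts no positive-dimensional subvariety. It is therefore finite, and it is an isomorphism because $\XX$ is normal.
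\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tc}]
Proposition~\ref{prop:discs} gives necessity. If $\XX_0$ is smooth, Arezzo and Tian \cite{arezzo-tian} construct an $S^1$-invariant solution of \eqref{eq:hcma} that is smooth and fiberwise K\"ahler on a neighborhood of $\XX_0$. A translation in $t$ makes it a smooth ray asymptotic to $(\XX,\mathcal L)$.
\end{proof}

\section{Dependence on the initial point}\label{sec:surface}

Let $C$ now be any curve of genus $g\ge2$, and let $N$ be a nontrivial line bundle of degree zero. Choose a nonsplit extension
\[
 0\longrightarrow\OO\longrightarrow W\longrightarrow N\longrightarrow0 .
\]
The bundle $W$ is simple, so the ruled surface $\pi:X=\PP(W)\to C$ has no vector fields. Let $Z_0$ be the section given by $\OO\subset W$, and let $\Phi$ be a fiber. Then $Z_0^2=\Phi^2=0$, these two classes generate the nef and pseudoeffective cones, and $K_X\equiv-2Z_0+(2g-2)\Phi$. Take $L=\OO(Z_0+b\Phi)$, where the integer $b\ge2$ will be chosen large.

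Scaling the extension class gives a test configuration $\XX$ with central fiber $\PP(\OO\oplus N)$. It is obtained from $X\times\CC$ by blowing up $Z_0\times\{0\}$ and contracting the strict transform of $X\times\{0\}$ along $\pi$. Its Monge--Amp\`ere measure is $\delta_{\ord_{Z_0}}$. The central fiber carries a locally product cscK metric in the given class. By a theorem of Chen \cite{chen-iv} (see also \cite{tosatti}), the K-energy of $(X,L)$ is bounded below.

\begin{lemma}\label{lem:surface}
We have $\beta(Z_0)=0$. Up to rescaling $t$ and adding a linear function of $t$, every nontrivial smooth ray with nonpositive slope is the maximal ray of $\XX$ from its initial point.
\end{lemma}

\begin{proof}
For $L'=aZ_0+bF$ with $F=\Phi$ and $0<a<b$, we have $\vol L'=2ab$. Hence
\[
 S_{L'}(Z_0)=\frac a2,\qquad S_{L'}(Z_0+\Phi)=\frac a2-\frac{a^2}{6b}.
\]
By \eqref{eq:beta}, $\beta(Z_0)=0$, while a prime divisor $Z\equiv Z_0+\Phi$ has
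\[
 \beta(Z)=\frac2{3b}+\frac{g-1}{3b^2}>0 .
\]
The divisor $Z$ of Corollary~\ref{cor:bundle} is numerically equivalent to $dZ_0+e\Phi$, with integers $d\ge1$ and $e\ge0$. This representative must be reduced, so $d=1$ and $e\le1$. The computation above excludes $e=1$. A curve other than $Z_0$ in the class of $Z_0$ would be a disjoint section and would split $W$. Hence $Z=Z_0$, and (N1) identifies the ray.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
The Arezzo--Tian ray of $\XX$ has slope $\beta(Z_0)=0$. Since $X$ has no vector fields, \eqref{eq:second} shows that $\MM$ is strictly convex along it. Its derivative is therefore negative for all $t$, which is (D2).

To construct $u_0$, we use a branched model similar to that of \cite{guo-sheng}. The function
\[
 \rho(z)=\tfrac38\log\bigl(|z^2-1|^2+1\bigr)+\tfrac14\log(1+|z|^2)
\]
is the weight of a smooth positively curved metric on $\OO_{\PP^1}(1)$. It is even, and $\rho(1)<\rho(0)$. Its minimum on $\CC$ is therefore attained at two distinct points $\pm z_0$.

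Fix $c_0\in C$. Trivialize $X$ over a neighborhood of $c_0$ so that $Z_0=\{z=\infty\}$, and let $\sigma$ be the canonical section of $\OO(Z_0)$. By a partition of unity on $C$, choose a smooth fiberwise positive metric on $\OO(Z_0)$ with $-\log|\sigma|^2=\rho(z)$ over a smaller neighborhood of $c_0$. The minimum of $-\log|\sigma|^2$ on $\pi^{-1}(c)$ is a continuous function of $c$, constant near $c_0$. Choose a smooth function $m$ on $C$ that lies below it and agrees with it near $c_0$.

Tensor this metric with the pullback of the $b$th power of a positive metric on the degree one bundle defining $\Phi$. For $b$ large, the curvature $\omega$ of the resulting metric on $L$ is K\"ahler, and
\[
 \varphi=\log|\sigma|^2+\pi^*m
\]
is $\omega$-plurisubharmonic. We have $\varphi\le0$, with equality at the two points $p_\pm=(c_0,\pm z_0)$. We take this background metric as the initial point, so $u_0=0$.

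Suppose that a nontrivial smooth ray from $u_0$ has nonpositive slope. By Lemma~\ref{lem:surface}, we may take it to be the maximal ray of $\XX$. This ray is asymptotic to $\XX$, and by \cite{rwn} it equals
\[
 u_t=\sup_{0\le\lambda\le1}(\varphi_\lambda+\lambda t),
\]
where $\varphi_\lambda$ is the largest nonpositive $\omega$-plurisubharmonic function with Lelong number at least $\lambda$ along $Z_0$. Thus $\varphi+t\le u_t\le t$. It follows that $u_t(p_\pm)=t$. By convexity in $t$ we have $\dot u_t\le1$, so $\dot u_t$ attains its maximum at $p_\pm$. The leaves through these two points are therefore constant.

The points $p_\pm$ lie in the same fiber of $\pi$ and outside $Z_0$. By the description of $\XX$, the curves $\{p_\pm\}\times\CC^*$ have the same limit point in $\XX_0$. This contradicts the disjointness of the discs in Proposition~\ref{prop:discs}.
\end{proof}

\section{Discussion}\label{sec:discussion}

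The fourfold of Theorem~\ref{thm:main} does have a weak destabilizing ray, as the results of \cite{chen-cheng,darvas-lu} suggest. It has symplectic potential $w_1+t|\xi|$. This ray is a limit of initial portions of the geodesic segments from $\varphi_1$ to $\varphi_\varepsilon$. By convexity and lower semicontinuity, $\MM$ is bounded above along it, and hence nonincreasing. As in Berman's toric example \cite{berman}, its fiber form has a zero eigenvalue on a collar of growing width. One can remove the collar by replacing $|\xi|$ with a smooth even convex function, but this makes the slope positive because $P_0>0$ almost everywhere. Theorem~\ref{thm:main} shows that no other smooth ray does better.

Both examples lie on the boundary of stability, since their K-energy is bounded below. This is what excludes alternative (a) of Theorem~\ref{thm:dichotomy}. Our results therefore make no assertion about manifolds with a ray of negative slope, or about uniform inequalities restricted to smooth rays. We also do not decide whether (D1) implies (D2) in dimensions two and three.

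\section*{Use of generative AI}
This manuscript was produced by an AI model and has not been independently refereed.

\end{document}
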